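\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}

\title{On Brill--Noether General Curves with Non-Surjective Wahl Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wahl conjectured that a Petri general curve of genus at least $8$ lies on a K3 surface if and only if its Wahl map is not surjective. Du Val curves on Halphen surfaces are known to give counterexamples. We determine which further curves have to be allowed: a Brill--Noether general curve of genus $g\geq 16$ has non-surjective Wahl map if and only if it lies on a K3 surface, is a du Val curve, or is a Treibich curve on an elliptic ruled surface. This follows from a classification of Brill--Noether general curves on anticanonical surfaces, in which the rational case needs only $K_X.C\leq 0$. Using Lazarsfeld--Mukai bundles, we also decide, in every genus, exactly which du Val and Treibich curves are Brill--Noether general.
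\end{abstract}
\maketitle

\section{Introduction}

\noindent A theorem of Wahl \cite{Wahl87} states that the map
$$
\Phi_C\colon \textstyle\bigwedge^2H^0(C,\omega_C)\to H^0(C,\omega_C^{3}),\qquad s\wedge t\mapsto s\,dt-t\,ds,
$$
is not surjective if the smooth complex curve $C$ of genus $g\geq2$ lies on a K3 surface. Many curves with special linear series also have non-surjective Wahl map, whereas general K3 sections are Petri general \cite{Lazarsfeld}. Following a suggestion of Voisin \cite{Voisin}, Wahl therefore conjectured the converse for Petri general curves of genus $g\geq 8$ \cite{Wahl97}.

Arbarello--Bruno--Sernesi \cite{ABS} proved that a Petri general curve of genus $g\geq12$ with non-surjective Wahl map lies on a K3 surface \emph{or on a limit of K3 surfaces}. Limits cannot be dispensed with. A \emph{du Val curve} has a plane model of degree $3g$ with eight points of multiplicity $g$ and one of multiplicity $g-1$. The general du Val curve is Petri general \cite{ABFS}, and in odd genus $g\geq13$ it lies on no K3 surface \cite{AB}. Further Brill--Noether general examples come from elliptic ruled surfaces, by work of Treibich \cite{Treibich} and Farkas--Tarasca \cite{FT}. We call these \emph{Treibich curves} (Definition~\ref{def:pairs}).

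This leaves the problem of finding all the exceptions to Wahl's conjecture. The analysis in \cite{ABS} ends with a list of candidate surfaces, including five types of plane models in each genus, and it does not determine which candidates occur. We show that from genus $16$ on, the two known constructions are the only ones. We only need $C$ to be \emph{Brill--Noether general}, meaning that it carries no $g^r_d$ with $\rho(g,r,d)=g-(r+1)(g-d+r)<0$.

\begin{theorem}[Theorem \ref{thm:wahl}]\label{intro:wahl}
Let $C$ be a Brill--Noether general curve of genus $g\geq16$. Then $\Phi_C$ is not surjective if and only if $C$ lies on a K3 surface, is a du Val curve, or is a Treibich curve.
\end{theorem}

In particular, the counterexamples to Wahl's conjecture depend on at most $g+10$ moduli (Corollary~\ref{cor:moduli}). The main step is a classification of pairs. Its first part does not assume that $-K_X$ is effective.

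\begin{theorem}[Theorems \ref{thm:rational} and \ref{thm:ruled}]\label{intro:pairs}
Let $C$ be a Brill--Noether general curve of genus $g\geq16$ on a smooth projective surface $X$.
\begin{enumerate}[(i)]
\item If $X$ is rational and $K_X.C\leq0$, then $(X,C)$ is birational to a du Val pair.
\item Suppose that $X$ is birationally ruled over a curve $B$ of positive genus, that $C\to B$ has degree at least $2$, and that some divisor in $|-K_X|$ does not contain $C$. Then $(X,C)$ is birational to a Treibich pair.
\end{enumerate}
\end{theorem}

To complete the classification, we determine which of these pairs really contain a Brill--Noether general curve. The answer depends only on the \emph{index} of the pair (Section~\ref{sec:pairs}), which extends the classical index of a Halphen surface.

\begin{theorem}[Theorem \ref{thm:BN}]\label{intro:BN}
Let $(X,C)$ be a du Val or Treibich pair of genus $g\geq2$ and index $\nu\in\ZZ_{>0}\cup\{\infty\}$. Then $C$ is Brill--Noether general if and only if $2\nu\geq g+2$.
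\end{theorem}

Under generality assumptions on the surface or on the curve, Brill--Noether theorems for such pairs were proved in \cite{ABFS,FFR,FT,Treibich}, and the Clifford index of du Val curves was studied in \cite{Arbarello}. Theorem~\ref{intro:BN} covers every smooth member of the linear system. It also allows $(-2)$-curves and reducible or non-reduced anticanonical divisors.

Two questions are not answered here. Theorems~\ref{intro:wahl} and~\ref{intro:pairs} do not cover $12\leq g\leq15$ (see Remark~\ref{rem:15}), and we do not decide which du Val or Treibich curves also lie on a K3 surface.

\medskip\noindent
For Theorem~\ref{intro:pairs}(i), we bring the class of $C$ into Cremona standard form. As in \cite{ABS}, we test it against the pencil of cubics through the eight points of highest multiplicity. We then test it against the du Val systems of genus $2$ and $3$ and against a net of quartics through ten points, which together remove almost all remaining candidates. For Theorem~\ref{intro:BN}, we blow up until $C$ is disjoint from an anticanonical divisor $Z$. Lazarsfeld--Mukai bundles are trivial along $Z$, and simple bundles with this property satisfy the same numerical inequality as on a K3 surface.

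\medskip\noindent
Section~\ref{sec:prelim} introduces the two kinds of pairs and the bundles that we use. Sections~\ref{sec:BN} and~\ref{sec:classification} prove Theorems~\ref{intro:BN} and~\ref{intro:pairs}, respectively, and Section~\ref{sec:wahl} applies them to the Wahl map.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
\begin{itemize}
\item We work over $\mathbb C$. A \emph{pair} $(X,C)$ consists of a smooth projective surface and a smooth irreducible curve on it of genus $g\geq2$. Two pairs are \emph{birational} if a birational map of the surfaces induces an isomorphism of the curves.
\item Linear and numerical equivalence are written $\sim$ and $\equiv$. The zero divisor counts as effective. We put $q=h^1(X,\OO_X)$.
\item After a blow-up, $C$ denotes the strict transform, and other classes are pulled back unless stated otherwise.
\end{itemize}

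\subsection{Du Val and Treibich pairs}\label{sec:pairs}

\begin{definition}\label{def:pairs}
Let $(X,C)$ be a pair.
\begin{enumerate}[(i)]
\item It is a \emph{du Val pair} if $X$ is rational, $D\coloneqq-K_X$ is nef with $D^2=0$, and $C\sim gD+R$ for a $(-1)$-curve $R$. In this case we put $T\coloneqq D+R$.
\item It is a \emph{Treibich pair} if $X=\PP(V)$, where $V$ is an extension of two line bundles of degree zero on an elliptic curve, and $C\equiv gD+T$. Here $D$ is a section with $D^2=0$ and $T$ is a fibre.
\end{enumerate}
The curves occurring in such pairs are called \emph{du Val curves} and \emph{Treibich curves}.
\end{definition}

In case (i), contracting $R$ gives a weak del Pezzo surface of degree one. Hence $X$ is the blow-up of $\PP^2$ in nine possibly infinitely near points, and $C$ has the plane model described in the introduction. In both cases $D$ and $T$ are nef, and
\begin{equation}\label{eq:DT}
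D^2=0,\qquad C.D=T.D=1,\qquad C.T=g,\qquad -K_X\equiv(1+q)D.
\end{equation}
There is at most one fibration $X\to\PP^1$ with connected fibres whose fibre class $F$ is numerically proportional to $D$. If it exists, then $F\equiv\nu D$ with $\nu=C.F$, and we call $\nu$ the \emph{index} of the pair. Otherwise the index is $\nu=\infty$.

\begin{lemma}\label{lem:Y}
Let $(X,C)$ be a du Val or Treibich pair. After $1+q$ blow-ups at points of $C$, we obtain a surface $Y$ with a divisor $Z\in|-K_Y|$ disjoint from $C$. In particular $\OO_Y(C)|_C\simeq\omega_C$. Moreover, $h^0(\OO_Z)=1+q$, and the coboundary
$$
\partial\colon H^0(C,\omega_C)\to H^1(Y,\OO_Y)
$$
of the sequence $0\to\OO_Y\to\OO_Y(C)\to\omega_C\to0$ vanishes.
\end{lemma}

\begin{proof}
The class $-K_X$ is effective. For a du Val pair this follows from Riemann--Roch. For a Treibich pair, $H^0(-K_X)$ is the space of traceless endomorphisms of $V$, which is nonzero. By \eqref{eq:DT}, no anticanonical divisor contains $C$. Blow up a point where such a divisor meets $C$, and subtract the exceptional curve from its total transform. The result is an effective anticanonical divisor whose degree on $C$ is one less. After $1+q$ steps we obtain $Z$.

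Let $\zeta\colon H^1(\omega_Y)\to H^1(\OO_Y)$ be multiplication by an equation of $Z$. Under Serre duality it corresponds to the pairing
$$
H^1(\omega_Y)\otimes H^1(\omega_Y)\to H^2(\omega_Y^2)\to H^2(\omega_Y),
$$
which is alternating. Since $h^1(\omega_Y)=q\leq1$, we get $\zeta=0$. The sequence $0\to\omega_Y\to\OO_Y\to\OO_Z\to0$ now gives $h^0(\OO_Z)=1+q$. Finally, multiplication by the equation of $Z$ maps $0\to\omega_Y\to\omega_Y(C)\to\omega_C\to0$ to the sequence in the statement, and it is an isomorphism on the last terms. So $\partial$ factors through $\zeta$.
\end{proof}

\subsection{Lazarsfeld--Mukai bundles}\label{sec:LM}
Let $Y$ be as in Lemma~\ref{lem:Y}. For a vector bundle $G$ on $Y$ we put $s(G)\coloneqq\rk G+\ch_2(G)$. Let $A$ be a line bundle on $C$ such that $A$ and $\omega_C\otimes A^\vee$ are globally generated. As in \cite{Lazarsfeld}, let $\EE$ be the dual of the kernel of $H^0(A)\otimes\OO_Y\to A$. It is a vector bundle with $H^0(\EE^\vee)=0$, and there is an exact sequence
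\begin{equation}\label{eq:LM}
0\to H^0(A)^\vee\otimes\OO_Y\to\EE\to\omega_C\otimes A^\vee\to0 .
\end{equation}
Thus $\EE|_Z$ is trivial, $c_2(\EE)=\deg A$, and
$$
\rk\EE=h^0(A),\qquad c_1(\EE)=C,\qquad s(\EE)=h^1(A).
$$
Each $a\in H^0(A)$ induces a map from \eqref{eq:LM} to the sequence in Lemma~\ref{lem:Y}. The coboundary of \eqref{eq:LM} therefore sends a section $b$ to $a\mapsto\partial(ab)=0$. Hence all sections of $\omega_C\otimes A^\vee$ lift, and $\EE$ is globally generated.

\subsection{Degree bounds}
A curve is Brill--Noether general if and only if $h^0(A)h^1(A)\leq g$ for every line bundle $A$. On such a curve, a linear series of dimension $s-1$ has degree at least $\tau_s\coloneqq g+s-1-g/s$. We will use
$$
\tau_2=\frac g2+1,\qquad \tau_3=\frac{2g}3+2,\qquad \tau_4=\frac{3g}4+3 .
$$

\begin{lemma}\label{lem:degree}
Let $C$ be a Brill--Noether general curve on a rational surface $X$ with $K_X.C\leq0$. If $M\in\Pic(X)$ satisfies $M.C\geq0$ and $\chi(M)=s$ with $2\leq s\leq g$, then $M.C\geq\tau_s$.
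\end{lemma}

\begin{proof}
We have $C^2\geq2g-2>0$. By the Hodge index theorem, a linear system of positive dimension has positive degree on $C$, so $h^0(K_X-M)\leq1$. Hence $M$ is effective. Since $p_g(X)=0$, this forces $h^0(K_X-M)=0$, and so $h^0(M)\geq s$. If $M-C$ is effective, then $M.C\geq2g-2\geq\tau_s$. Otherwise $H^0(M)$ injects into $H^0(M|_C)$.
\end{proof}

\section{Brill--Noether Theorem for du Val and Treibich Curves}\label{sec:BN}

In this section $(X,C)$ is a du Val or Treibich pair of index $\nu$, and $Y$ and $Z$ are as in Lemma~\ref{lem:Y}. We begin with the analogue of Mukai's inequality for simple sheaves on K3 surfaces \cite{Mukai}.

\begin{lemma}\label{lem:mukai}
Let $G$ be a simple vector bundle of rank $r$ on $Y$ such that $G|_Z$ is trivial. Then $r\,s(G)\leq\frac12c_1(G)^2+1$.
\end{lemma}

\begin{proof}
Put $\mathcal A=G^\vee\otimes G$. The sequence $0\to\mathcal A\otimes\omega_Y\to\mathcal A\to\OO_Z^{r^2}\to0$, Serre duality and Lemma~\ref{lem:Y} give
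$$
r^2(1+q)\leq h^0(\mathcal A)-h^2(\mathcal A)+h^1(\mathcal A)=2-\chi(\mathcal A).
$$
Now substitute $\chi(\mathcal A)=r^2(1-q)+2r\ch_2(G)-c_1(G)^2$.
\end{proof}

The next argument is Lazarsfeld's \cite[Lemma~1.3]{Lazarsfeld}. We use it for generically globally generated sheaves, as in \cite[Section~2.4]{GK}.

\begin{lemma}\label{lem:nonsimple}
Let $G$ be a generically globally generated vector bundle on $Y$ with $c_1(G).D=1$. If $G$ is not simple, it has a nonzero torsion-free quotient $Q$ such that $c_1(Q).D=0$ and $c_1(G)-c_1(Q)$ is effective.
\end{lemma}

\begin{proof}
Subtracting an eigenvalue from a non-scalar endomorphism gives $\phi\neq0$ with $\det\phi=0$. Let $Q_1$ be its image and $Q_2$ the torsion-free part of its cokernel. Both are nonzero and generically globally generated, so their determinants are effective. The class $c_1(G)-c_1(Q_1)-c_1(Q_2)$ is the first Chern class of a torsion sheaf, hence is also effective. As $D$ is nef, one of the $Q_i$ has $c_1(Q_i).D=0$.
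\end{proof}

\begin{lemma}\label{lem:vertical}
Let $Q\neq0$ be a globally generated torsion-free sheaf on $Y$ with $\Hom(Q,\OO_Y)=0$ and $c_1(Q).D=0$. Then $\nu<\infty$ and $c_1(Q)\sim jF$ with $j\geq\rk Q$. If $j=1$, then $Q\simeq\OO_Y(F)$.
\end{lemma}

\begin{proof}
Put $r=\rk Q$. The line bundle $L=\det Q$ is generated outside a finite set. It is nontrivial, since otherwise $r$ general sections would trivialize $Q^{\vee\vee}$. It is nef and orthogonal to $D$, so it is numerically proportional to $D$ by the Hodge index theorem. Thus $L^2=0$, and $|L|$ is basepoint-free and maps $Y$ onto a curve.

The Stein factorization $\varphi$ of this map factors through $X$. Its target is $\PP^1$, because either $X$ is rational or the target is dominated by the rational curve $T$. Hence $\nu<\infty$.

On a general fibre of $\varphi$, the bundle $Q^{\vee\vee}$ is globally generated of degree zero, hence trivial. So $\varphi^*\varphi_*Q^{\vee\vee}\to Q^{\vee\vee}$ is a map of vector bundles of rank $r$. It is surjective outside a finite set and is therefore an isomorphism. This shows that $Q^{\vee\vee}\simeq\bigoplus_{i=1}^r\OO_Y(a_iF)$, and $\Hom(Q,\OO_Y)=0$ forces all $a_i\geq1$. If $\sum a_i=1$, then $Q\subseteq\OO_Y(F)$ contains two independent sections, so $Q=\OO_Y(F)$.
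\end{proof}

\begin{theorem}\label{thm:BN}
The curve $C$ is Brill--Noether general if and only if $2\nu\geq g+2$.
\end{theorem}

\begin{proof}
If $2\nu\leq g+1$, then $|F|$ cuts out a $g^1_\nu$ with $\rho<0$.

Suppose that $2\nu\geq g+2$ and that $C$ is not Brill--Noether general. Choose $A$ maximizing the product of $r=h^0(A)$ and $s=h^1(A)$. Then $rs>g$, so $r,s\geq2$. By maximality, $A$ and $\omega_C\otimes A^\vee$ have no basepoints. Let $\EE$ be the bundle of Section~\ref{sec:LM}.

By Lemma~\ref{lem:mukai}, $\EE$ is not simple. Lemmas~\ref{lem:nonsimple} and~\ref{lem:vertical} show that $\nu<\infty$ and give a torsion-free quotient with determinant $jF$, where $j\geq1$ and $C-jF$ is effective. But
\begin{equation}\label{eq:twoF}
(C-jF).T=g-j\nu<0\qquad\text{for }j\geq2,
\end{equation}
and $T$ is nef. Hence $j=1$, and we obtain an exact sequence of vector bundles
$$
0\to\EE'\to\EE\to\OO_Y(F)\to0 .
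$$

Let $Q'$ be a nonzero torsion-free quotient of $\EE'$ with $c_1(Q').D=0$. Pushing out the sequence along $\EE'\to Q'$ gives a torsion-free quotient of $\EE$ of rank at least two, with determinant $c_1(Q')+F$. Lemma~\ref{lem:vertical} yields
\begin{equation}\label{eq:quot}
c_1(Q')\sim j'F\qquad\text{with }j'\geq1 .
\end{equation}

We claim that $\EE'$ is simple. Since $\EE$ is globally generated, $H^0(\EE)\to H^0(\OO_Y(F))$ is onto. By the snake lemma, the cokernel of $H^0(\EE')\otimes\OO_Y\to\EE'$ is a quotient of $\OO_Y(-F)$. By \eqref{eq:quot} it is a proper quotient, so $\EE'$ is generically globally generated. If $\EE'$ were not simple, Lemma~\ref{lem:nonsimple} and \eqref{eq:quot} would make $C-F-j'F$ effective, contradicting \eqref{eq:twoF}. This proves the claim.

As $Z.F=0$, a general fibre is disjoint from $Z$. Thus $\EE'|_Z$ is the kernel of a surjection $\OO_Z^r\to\OO_Z$. On each connected component of $Z$ one entry of this map is a unit, so $\EE'|_Z$ is trivial. We have $s(\EE')=s-1$ and $c_1(\EE')^2=2g-2-2\nu$. Lemma~\ref{lem:mukai} therefore gives $(r-1)(s-1)\leq g-\nu$, and
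$$
rs\leq2(r-1)(s-1)+2\leq2g-2\nu+2\leq g,
$$
a contradiction.
\end{proof}

\section{Brill--Noether General Curves on Rational and Ruled Surfaces}\label{sec:classification}

Throughout this section $C$ is Brill--Noether general of genus $g\geq16$. Thus every pencil on $C$ has degree at least $9$, and every net has degree at least $13$.

\subsection{Standard form}\label{sec:standard}
Let $Y$ be the blow-up of $\PP^2$ in $N\geq10$ possibly infinitely near points, and suppose that $C\subset Y$ satisfies $K_Y.C=0$. Let $H,E_1,\dots,E_N$ be the usual basis of $\Pic(Y)$. The reflections in the simple roots $H-E_1-E_2-E_3$ and $E_i-E_{i+1}$ generate a group $W$ of isometries fixing $K_Y$.

If a class $x$ meets all simple roots non-negatively, then $wx-x$ is a non-negative combination of simple roots for every $w\in W$ \cite[Proposition~3.12]{Kac}. This applies to $H$ and $E_N$. So all classes $wH$ and $wE_i$ have non-negative degree on $H$, and they are effective by Riemann--Roch.

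Choose $w$ minimizing $C.wH\geq0$, replace the basis by its image under $w$, and reorder the $E_i$. The $E_i$ are still effective, and
$$
C\sim dH-\sum m_iE_i,\qquad m_1\geq\dots\geq m_N\geq0,\qquad d\geq m_1+m_2+m_3 .
$$
Put $D_i=3H-E_1-\dots-E_i$ and $D=D_9$.

\begin{proposition}\label{prop:numerical}
In this basis, $C\sim gD+E_9-E_{10}$.
\end{proposition}

\begin{proof}
Put $n=m_9$, $m=m_{10}$, $a_0=d-m_1-m_2-m_3$ and $a_i=m_i-m_{i+1}$ for $i\geq1$. Then
$$
C\sim P+nD-\sum_{j\geq10}m_jE_j,
$$
where $P=P_0+P_1$ with
$$
P_0=a_0H+a_1(H-E_1)+a_2(2H-E_1-E_2),\qquad P_1=\sum_{i=3}^8a_iD_i .
$$
Set
$$
k=P.D=C.D,\qquad p=P.(H-E_1),\qquad p_0=a_0+a_2,\qquad t=a_3+\dots+a_8,
$$
so that $p=p_0+2t$. The condition $K_Y.C=0$ says that $k=\sum_{j\geq10}m_j$. In particular $m\leq k$, and
\begin{equation}\label{eq:genus}
2g-2=P^2+nk+\epsilon,\qquad\text{where }\ \epsilon\coloneqq\sum_{j\geq10}m_j(n-m_j)\geq k(n-m)\geq0 .
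\end{equation}

We have $P_0^2\geq p_0^2$ and $P_0.D_i=P_0.D\geq3p_0$. Moreover $D_i.D_j=\max(D_i.D,D_j.D)$, so $P_1^2\geq t\,P_1.D$. Together these give
\begin{equation}\label{eq:P}
P^2\geq P_0^2+t(k+P_0.D)\geq p_0^2+3tp_0+tk .
\end{equation}
Note also that $P^2$ and $k=-K_Y.P$ have the same parity.

The classes $aD+E_9$, $H-E_1$, $H-E_1+D-E_{10}$ and $D_7$ have Euler characteristics $a+1$, $2$, $3$ and $3$. With $u\coloneqq2n-m\geq n$, Lemma~\ref{lem:degree} gives
\begin{align}
n+ak&\geq\tau_{a+1}\qquad(a=1,2,3),\label{eq:A}\\
2n+p&\geq\tau_2,\label{eq:B}\\
u+k+p&\geq\tau_3,\label{eq:C}\\
k+n+m_8&\geq\tau_3.\label{eq:D}
\end{align}

\smallskip\noindent\emph{The case $k\leq3$.}
Every class in the expression for $P$ has positive degree on $D$, and only $D_8$ has degree one. If $k=0$, then $C\sim nD$, contradicting $C^2>0$. If $k=1$, then $P=D_8=D+E_9$, and \eqref{eq:genus} gives $g=n+1$. This is the asserted class.

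If $k=2$, then \eqref{eq:genus} gives $n\leq(g+1)/2$, and \eqref{eq:A} with $a=3$ yields $g\leq14$. If $k=3$, then $P^2\geq1$ by parity. So \eqref{eq:genus} gives $n\leq g/3+1$, and \eqref{eq:A} with $a=2$ yields $g\leq15$.

It remains to exclude $k\geq4$. From \eqref{eq:genus} and \eqref{eq:A} with $a=1$ we obtain
\begin{equation}\label{eq:A1}
n+k\geq9,\qquad P^2+\epsilon+(n-4)(k-4)\leq10 .
\end{equation}

\smallskip\noindent\emph{The case $k\geq4$ and $n\geq4$.}
By \eqref{eq:genus} and \eqref{eq:C} we have $P^2+ku\leq3(u+k+p)-8$, that is,
$$
P^2+(u-3)(k-3)\leq3p+1 .
$$
Since $u,k\geq4$ and $u+k+p\geq13$, we have $(u-3)(k-3)\geq u+k-7\geq6-p$. Hence $P^2\leq4p-5$. Combined with \eqref{eq:P}, this gives
$$
(p_0-2)^2+1+3tp_0\leq t(8-k)\leq4t,
$$
which fails for $t=0$ and for $t=1$. So $t\geq2$, and \eqref{eq:P} and \eqref{eq:A1} give $2k\leq P^2\leq10-\epsilon$. If $k=5$, then $P^2=10$, which has the wrong parity. If $k=4$, then $n\geq5>m$, so $\epsilon\geq4$, which is again impossible.

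\smallskip\noindent\emph{The case $k\geq4$ and $n\leq3$.}
By \eqref{eq:genus} and \eqref{eq:B} we have $p\geq9-2n$ and $P^2+nk+\epsilon\leq8n+4p-6$. Using \eqref{eq:P}, we get
\begin{equation}\label{eq:B1}
(p_0-2)^2+2+3tp_0+\epsilon\leq(t+n)(8-k).
\end{equation}
Thus $k\leq7$. As $n+k\geq9$, there are three possibilities.
\begin{enumerate}[(i)]
\item $(n,k)=(2,7)$. Here $p\geq5$, so \eqref{eq:P} gives $P^2\geq21$. But \eqref{eq:A1} gives $P^2\leq16$.
\item $(n,k)=(3,7)$. Some $m_j$ with $j\geq10$ equals $1$ or $2$, so $\epsilon\geq2$, and \eqref{eq:A1} gives $P^2\leq11$. Since $p\geq3$, inequality \eqref{eq:P} leaves only $(p_0,t)=(3,0)$ and $(1,1)$. Both violate \eqref{eq:B1}.
\item $(n,k)=(3,6)$. Here \eqref{eq:A1} gives $P^2+\epsilon\leq12$, while $p\geq3$ and \eqref{eq:P} give $P^2\geq9$. Hence $\epsilon<k$, so $m=u=3$, and \eqref{eq:C} gives $p\geq4$. Now \eqref{eq:P} forces $t=2$, $P_0=0$ and $P^2=12$. Write $P=D_i+D_j$ with $i\leq j$. The equations $(9-i)+(9-j)=6$ and $3(9-i)+(9-j)=12$ give $i=j=6$. Then $m_8=3$, and \eqref{eq:D} reads $12\geq\tau_3$, which is false.\qedhere
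\end{enumerate}
\end{proof}

\begin{remark}\label{rem:15}
The class $19H-6(E_1+\dots+E_9)-3E_{10}$ has genus $15$ and satisfies \eqref{eq:A}--\eqref{eq:D}. So these inequalities do not suffice in genus $15$. We do not decide whether this class contains a Brill--Noether general curve.
\end{remark}

\subsection{Rational surfaces}
The basis chosen above need not come from a morphism to $\PP^2$. We now recover the geometry from Proposition~\ref{prop:numerical}.

\begin{theorem}\label{thm:rational}
Suppose that $C$ lies on a rational surface $X$ with $K_X.C\leq0$. Then successively contracting $(-1)$-curves of degree at most one on $C$ leads to a du Val pair.
\end{theorem}

\begin{proof}
These contractions keep $C$ smooth and do not increase $K_X.C$, so we may assume that $X$ contains no such $(-1)$-curve. Then $2K_X+C$ is nef. Indeed, by the cone theorem it would otherwise be negative on the fibre of a $\PP^1$-bundle or on a line in $\PP^2$, and $C$ would have gonality at most four.

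Let $Y\to X$ be the blow-up of $-K_X.C$ distinct points of $C$ and of sufficiently many general points of $X$. Then Section~\ref{sec:standard} applies to $Y$, and $C\sim gD+E_9-E_{10}$ by Proposition~\ref{prop:numerical}. The class $D$ is effective by Riemann--Roch, since $(K_Y-D).C<0$. As $D^2=0$ and $C.D=1$, the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
x^2\leq2(x.D)(x.C)-(x.D)^2\,C^2\qquad\text{for every class }x .
\end{equation}

We claim that the exceptional curves of $Y\to X$ have exactly the classes $E_{10},\dots,E_N$. Let $\Gamma$ be one of these curves. Since $\Gamma^2=-1$ and $\Gamma.C\in\{0,1\}$, inequality \eqref{eq:hodge} gives $\Gamma.D=0$. The orthogonal complement of $D$ in $\langle H,E_1,\dots,E_9\rangle$ is even and negative semidefinite, with radical $\ZZ D$. Together with $K_Y.\Gamma=-1$, this shows that $\Gamma\sim cD+E_j$ for some $j\geq10$, where $c+m_j\in\{0,1\}$. The value $c=1$ is impossible, because $|\Gamma|$ has no reducible member. If $c=-1$, then $j=10$, and $K_Y\sim\Gamma+\sum_{i>10}E_i$ would be effective. Hence $c=0$.

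Conversely, suppose that some $E_j$ with $j\geq10$ is not the class of an exceptional curve. Then it is orthogonal to all of them, so it is the pullback of an effective class on $X$. On this class $2K_X+C$ has degree $m_j-2<0$, a contradiction. This proves the claim.

It follows that $\Pic(X)=\langle H,E_1,\dots,E_9\rangle$, and that on $X$ we have $-K_X\sim D$ and $C\sim gD+E_9$. Inequality \eqref{eq:hodge} also holds on $X$, with $C^2=2g-1$. If an irreducible curve $\Gamma\subset X$ had $\Gamma.D=-j<0$, then $\Gamma^2\leq-(2g-1)j^2$, whereas adjunction gives $\Gamma^2\geq-2-j$. So $D$ is nef.

Finally, write an effective divisor of class $E_9$ as $R+\Delta$, where $R$ is irreducible with $R.D=1$ and $\Delta$ is effective with $\Delta.D=0$. Then $\Delta^2\leq0$ and $E_9.\Delta=C.\Delta\geq0$. By adjunction,
$$
-1\leq R^2=-1-2\,C.\Delta+\Delta^2 .
$$
Hence $C.\Delta=\Delta^2=0$, and $\Delta=0$ by the Hodge index theorem. So $E_9$ is the class of the $(-1)$-curve~$R$.
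\end{proof}

\subsection{Irrational ruled surfaces}

\begin{theorem}\label{thm:ruled}
Suppose that $C$ lies on a surface $X$ that is birationally ruled over a curve $B$ of genus $q\geq1$, and that $C\to B$ has degree $a\geq2$. If some $Z\in|-K_X|$ does not contain $C$, then $(X,C)$ is birational to a Treibich pair.
\end{theorem}

\begin{proof}
Blowing up as in Lemma~\ref{lem:Y}, we may assume that $Z\cap C=\emptyset$. Let $f$ be the class of a fibre. Since $K_X.f=-2$, the $(-1)$-curves in a reducible fibre have total multiplicity at least two, so one of them has degree at most $a/2$ on $C$. Repeatedly contracting such curves gives a morphism $\pi\colon X\to X_0=\PP(V)$. The multiplicities $m_i$ of $C_0=\pi(C)$ at the successive centres satisfy $m_i\leq a/2$.

Let $\sigma_0$ be the rational numerical class on $X_0$ with $\sigma_0^2=0$ and $\sigma_0.f=1$. Then $K_{X_0}\equiv-2\sigma_0+(2q-2)f$. Write $C_0\equiv a\sigma_0+bf$. From $K_X.C=0$ we get
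\begin{equation}\label{eq:ruled}
2b=a(2q-2)+\sum m_i,\qquad 2g-2=a^2(2q-2)+\sum m_i(a-m_i).
\end{equation}
Pulling back a minimal pencil from $B$ gives $g+2\leq2a\operatorname{gon}(B)\leq a(q+3)$.

Suppose that $q\geq2$. Then \eqref{eq:ruled} yields $(q-1)a(a-1)\leq4a-3$. So either $q=2$ and $a\leq4$, or $(q,a)=(3,2)$. In both cases $g+2\leq2a\operatorname{gon}(B)\leq16$, a contradiction.

Hence $q=1$ and $g+2\leq4a$, so $a\geq5$. Put $m=\max m_i\geq1$ and $u=a-m$. Then
\begin{equation}\label{eq:bu}
u\geq a/2,\qquad u\geq3,\qquad g-1\geq bu .
\end{equation}
The divisor $Z_0=\pi_*Z\in|-K_{X_0}|$ corresponds to a nonzero traceless endomorphism of $V$, so $V$ is not stable. A minimal section $\sigma$ therefore has $\sigma^2=-e\leq0$. Put $\gamma=C_0.\sigma\geq0$, so that $2b=2\gamma+ae$. The linear systems used below have degree at most two on $f$, so they restrict injectively to $C$.

\smallskip\noindent\emph{The case $e\geq1$.}
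Here $V$ splits, and some line bundle of class $\sigma+ef$ has $e+1$ independent sections. Its degree on $C$ is $\gamma+ae$. By \eqref{eq:bu} we have $2g-2\geq(2\gamma+ae)u$.

If $e\geq3$, this contradicts $2g-2\leq8a-6$. If $e=2$, it contradicts the inequality $2g-2\leq3\gamma+6a-8$, which expresses $\gamma+2a\geq\tau_3$. If $e=1$, then $\gamma+a\geq\tau_2$ gives
$$
(2\gamma+a)u\leq4(\gamma+a)-6 .
$$
This forces $u=3$ and $a\geq6+2\gamma$. As $a\leq2u=6$, we get $\gamma+a=6<\tau_2$, a contradiction.

\smallskip\noindent\emph{The case $e=0$.}
Now $\sigma\equiv\sigma_0$ is nef, and $b=\gamma$ is a positive integer. The divisor $Z_0\equiv2\sigma$ contains no fibre. It is the locus of eigenlines of an endomorphism with constant eigenvalues, so it is a sum of two possibly equal sections, each numerically equivalent to $\sigma$.

The divisor $Z=\pi^*Z_0-K_{X/X_0}$ is effective, so all centres of $\pi$ lie over $Z_0$. Multiplicities do not increase under blowing up. Hence $C_0$ has multiplicity $m$ at some point $x\in Z_0$, and we may choose $\sigma$ to be a component of $Z_0$ through $x$. In particular $m\leq C_0.\sigma=b$.

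For $j=1,2$, choose a line bundle $M_j\equiv j\sigma+f$ with $M_j|_\sigma\simeq\OO_\sigma(x)$. By Riemann--Roch it has at least $j+1$ independent sections. They all vanish at $x$, because $\sigma$ is elliptic. So $C$ carries a $g^j_{u+jb}$, and
$$
u+b\geq\tau_2,\qquad u+2b\geq\tau_3 .
$$
The first inequality and \eqref{eq:bu} give $(u-2)(b-2)\leq1$. Since $u\geq3$ and $u+b\geq9$, it follows that $b\leq2$. If $b=2$, then $u\leq(g-1)/2$, and the second inequality gives $g\leq9$.

Therefore $b=m=1$. The curve $C_0$ is smooth, and \eqref{eq:ruled} gives $a=g$. Since $e=0$, a twist of $V$ is an extension of line bundles of degree zero. So $(X_0,C_0)$ is a Treibich pair.
\end{proof}

\section{Application to Wahl's Conjecture}\label{sec:wahl}

A canonical curve $C\subset\PP^{g-1}$ is \emph{extendable} if it is a hyperplane section of a surface $S\subset\PP^g$ that is not a cone. We use two known results.
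\begin{enumerate}[(a)]
\item If $g\geq11$ and $\operatorname{Cliff}(C)\geq3$, then $C$ is extendable if and only if $\Phi_C$ is not surjective \cite{Wahl97,ABS}.
\item If $S$ is such an extension, then its minimal resolution $X$ is either a K3 surface, or a birationally ruled surface with an effective anticanonical divisor $Z$ that is contracted by $X\to S$ (\cite{Epema}; see also \cite[Section~1]{ABS}).
\end{enumerate}

\begin{theorem}\label{thm:wahl}
Let $C$ be a Brill--Noether general curve of genus $g\geq16$. Then $\Phi_C$ is not surjective if and only if $C$ lies on a K3 surface or belongs to a du Val or Treibich pair. Such a pair has index at least $g/2+1$, and every du Val or Treibich pair of genus $g$ and index at least $g/2+1$ occurs.
\end{theorem}

\begin{proof}
A line bundle with $h^0,h^1\geq2$ and Clifford index at most two has $h^0h^1\geq2(g-3)>g$. So $\operatorname{Cliff}(C)\geq3$, and (a) applies.

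Suppose that $\Phi_C$ is not surjective, and let $X\to S$ be as in (b). The surface $S$ is smooth along its smooth hyperplane section $C$, so $C$ lies on $X$. If $X$ is not a K3 surface, then $C$ is disjoint from $Z$, and so $K_X.C=0$. If $X$ is rational, we conclude by Theorem~\ref{thm:rational}.

Otherwise $X$ is birationally ruled over a curve of positive genus. If $C$ were a section, the general fibres would map to lines. Each of these would meet the finite image of $Z$, and $S$ would be a cone. So Theorem~\ref{thm:ruled} applies.

Conversely, curves on K3 surfaces have non-surjective Wahl map by \cite{Wahl87}. Let $C$ belong to a du Val or Treibich pair, and take $Y$ as in Lemma~\ref{lem:Y}. Then $H^0(\OO_Y(C))\to H^0(\omega_C)$ is onto. By Noether's theorem, the quotient of $\bigoplus_{j\geq0}H^0(\OO_Y(jC))$ by an equation of $C$ is the canonical ring of $C$, and both rings are generated in degree one. Hence $|C|$ maps $Y$ birationally onto a surface in $\PP^g$ with hyperplane section $C$. This surface is not a cone over $C$, because $h^1(\OO_Y)\leq1<g$. By (a), $\Phi_C$ is not surjective.

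The statement about the index is Theorem~\ref{thm:BN}.
\end{proof}

\begin{corollary}\label{cor:moduli}
For $g\geq16$, the Brill--Noether general curves that have non-surjective Wahl map and lie on no K3 surface are contained in a closed subset of $\mathcal M_g$ of dimension at most $g+10$.
\end{corollary}

\begin{proof}
Nine possibly infinitely near points of $\PP^2$ depend on $18$ parameters, and a du Val pair has $\dim|C|=h^0(\OO_C(C))=g$. The group $\mathrm{PGL}_3$ acts on these data with finite stabilizers, so du Val curves have at most $g+10$ moduli. The surface of a Treibich pair depends on at most two parameters, and $h^0(\OO_C(C))=g+1$. So Treibich curves have at most $g+3$ moduli. Now apply Theorem~\ref{thm:wahl}.
\end{proof}

\end{document}
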